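# The Szlenk index is a Lipschitz invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $Sz(Y)\le Sz(X)$ whenever the Banach space $Y$ is a Lipschitz quotient of $X$. In particular, Lipschitz isomorphic Banach spaces have the same Szlenk index, and separable $C(K)$ spaces are Lipschitz isomorphic only if they are linearly isomorphic. We also show that asymptotic uniform smoothability passes to Lipschitz quotients, and that every uniform quotient of $\ell_p$, $2<p<\infty$, is isomorphic to a linear quotient of $\ell_p$.

## 1. Introduction

Banach spaces are real and nonzero, and balls are closed. A map $f:X\to Y$ is a *Lipschitz quotient map* if it is Lipschitz and, for some $b>0$,
$$f(B(x,r))\supset B(f(x),br)\qquad(x\in X,\ r>0).\tag{1}$$
Every bi-Lipschitz bijection is such a map. A *uniform quotient map* is a uniformly continuous $f$ such that for each $r>0$ there is $\delta>0$ with $f(B(x,r))\supset B(f(x),\delta)$ for all $x$.

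### The problem and earlier results

It is a long-standing problem whether the Szlenk index is invariant under bi-Lipschitz bijections. It is recorded as open by Baudier and Lancien [BL] in December 2025. Cúth, Havelka, Rondoš and Sarı [CHRS] note in January 2026 that it is open even for $C(K)$ spaces with $K$ countable. The best earlier results I know are these.

* Godefroy, Kalton and Lancien [GKL2] settled the first infinite level. The condition $Sz(X)\le\omega$ is preserved, quantitatively, even by uniform homeomorphisms. They also proved that $c_0$ and the class of its subspaces are determined by their Lipschitz structure [GKL1].
* Johnson, Lindenstrauss and Schechtman [JLS] proved that a $C(K)$ space uniformly homeomorphic to $c_0$ is isomorphic to $c_0$.
* Lipschitz quotients of Asplund spaces are Asplund; see [BL, Theorem 3.8.7]. Using descriptive set theory, Dutrieux [D] obtained a non-explicit function $\psi:\omega_1\to\omega_1$ such that $Sz(Y)\le\psi(Sz(X))$ whenever $Y$ is a Lipschitz quotient of a separable Asplund space $X$.

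### New results

We solve the problem without separability assumptions, and show that Dutrieux's function can be taken to be the identity. The $\xi$-Szlenk power type $\mathbf p_\xi$ is defined in Section 2.

**Theorem A.** *If $Y$ is a Lipschitz quotient of $X$, then $Sz(Y)\le Sz(X)$, and $\mathbf p_\xi(Y)\le \mathbf p_\xi(X)$ for every ordinal $\xi$. In particular, Lipschitz isomorphic Banach spaces have the same Szlenk index and the same $\xi$-Szlenk power types.*

**Corollary B.** *Let $K,L$ be infinite compact metric spaces. Then $C(K)$ and $C(L)$ are Lipschitz isomorphic if and only if they are linearly isomorphic. Also, $C(L)$ is a Lipschitz quotient of $C(K)$ if and only if it is isomorphic to a linear quotient of $C(K)$.*

The next theorem extends the Lipschitz isomorphism theorems of [GKL1, GKL2] to quotients. Its proof does not use the Gorelik principle.

**Theorem C.** *Each of the following properties passes to Lipschitz quotients:*

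1. *having an equivalent asymptotically uniformly smooth (AUS) norm;*
2. *having an equivalent AUS norm of a given power type $p\in(1,\infty)$;*
3. *being isomorphic to a subspace of $c_0$.*

Bates, Johnson, Lindenstrauss, Preiss and Schechtman [BJLPS] asked whether every uniform quotient of $\ell_p$, $1<p\ne2<\infty$, is isomorphic to a linear quotient of $\ell_p$. Lima and Randrianarivony [LR] proved this for $p<2$. For $p>2$ it was known that $\ell_2$ is not a Lipschitz quotient of $\ell_p$ [JLPS]. A large-scale version of our argument settles this remaining range.

**Theorem D.** *For $2<p<\infty$, every uniform quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$.*

### Method and credit

The scheme comes from Causey's work on $L_p(X)$ [C1]. To a weak\* compact set $K\subset X^*$ he attaches a set $K_p$ built from $K$-valued functions. He controls it by a weighted game of order $\omega^\xi$ and a level-set estimate for the support function of $K$.

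We attach to $K$ the set $K^f$ of functionals $y^*$ for which $y^*\circ f$ has $K$-valued slopes. The main new step, in Section 3, compares the derivations of $K^f$ and $K$, at the price of a convex hull at every stage. Causey's game removes these convex hulls, because support functions do not detect them.

Section 4 gives a self-contained version of the game and the level-set estimate. Along the way it reproves the equality of the Szlenk and convex Szlenk indices. For separable spaces that equality is due to Lancien, Procházka and Raja [LPR], building on [HS], and I claim no novelty for it.

Lemma 1 is a form of the slicing argument for almost Fréchet differentiability (see [LP]). The norm $\operatorname{Lip}(y^*\circ f)$ and the averaging over scales in Section 6 are ideas from [GKL1, GKL2].

## 2. Preliminaries

Let $K\subset X^*$ be weak\* compact. Let $s_\varepsilon(K)$ be the set of $x^*\in K$ such that $\operatorname{diam}(K\cap V)>\varepsilon$ for every weak\* neighbourhood $V$ of $x^*$. Every such $x^*$ is the weak\* limit of a net $(x_i^*)$ in $K$ with $\|x_i^*-x^*\|>\varepsilon/2$. For convex $K$ put
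$$c_\varepsilon(K)=\overline{\operatorname{conv}}^{\,w^*}s_\varepsilon(K).$$
Both operations are monotone in $K$. They are iterated transfinitely, taking intersections at limit ordinals.

Let $Sz(X,\varepsilon)$ be the least $\alpha$ with $s^\alpha_\varepsilon(B_{X^*})=\emptyset$, or $\infty$ if there is none. Put $Sz(X)=\sup_\varepsilon Sz(X,\varepsilon)$. Define $Cz(X,\varepsilon)$ in the same way from $c_\varepsilon$. Clearly $Sz(X,\varepsilon)\le Cz(X,\varepsilon)$.

If $Sz(X)\le\omega^{\xi+1}$, compactness gives a least integer $n=Sz_\xi(X,\varepsilon)$ with $Sz(X,\varepsilon)\le\omega^\xi n$. As in [C1], put
$$\mathbf p_\xi(X)=\limsup_{\varepsilon\to0}\frac{\log Sz_\xi(X,\varepsilon)}{|\log\varepsilon|}.$$
If $Sz(X)>\omega^{\xi+1}$, put $\mathbf p_\xi(X)=\infty$.

We use two standard facts; see [C2, Proposition 2.1 and its proof].

* **(F1)** $Sz(X)<\infty$ if and only if $X$ is Asplund. In that case every continuous convex function on $X$ is Fréchet differentiable on a dense set, and $Sz(X)=\omega^\xi$ for some $\xi$.
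* **(F2)** If $Sz(X,\varepsilon)>\alpha$, then $Sz(X,\varepsilon/n)>\alpha n$ for all $n\in\mathbb N$. Hence $\mathbf p_\xi(X)\ge1$ whenever $Sz(X)>\omega^\xi$.

The support function of $K$ is $h_K(u)=\max_{x^*\in K}x^*(u)$, with $h_\emptyset=-\infty$. For a decreasing family of weak\* compact sets, compactness gives
$$\inf_i h_{K_i}=h_{\bigcap_i K_i}.\tag{2}$$

## 3. Lifting the derivation

For a Lipschitz function $\phi:X\to\mathbb R$ define
$$h_\phi(u)=\sup_{x\in X,\ t>0}\frac{\phi(x+tu)-\phi(x)}{t},\qquad D(\phi)=\{x^*\in X^*:x^*\le h_\phi\}.$$
The function $h_\phi$ is sublinear, and $|h_\phi(u)|\le\operatorname{Lip}(\phi)\|u\|$. By Hahn–Banach, $D(\phi)$ is a nonempty weak\* compact convex set with support function $h_\phi$. So for weak\* compact convex $K$,
$$D(\phi)\subset K\iff \phi(x')-\phi(x)\le h_K(x'-x)\ \text{ for all }x,x'\in X.\tag{3}$$

Call $x^*$ an *exposed slope* of $\phi$ if it is the Fréchet derivative of $h_\phi$ at some point $u$. By sublinearity, $x^*\in D(\phi)$ and $x^*(u)=h_\phi(u)$. If $X$ is Asplund, then
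$$D(\phi)=\overline{\operatorname{conv}}^{\,w^*}\{\text{exposed slopes of }\phi\},\tag{4}$$
because the support functions of the two sides agree on a dense set.

**Lemma 1.** *Let $x^*$ be an exposed slope of $\phi$, and let $R,\eta>0$. There are $x\in X$ and $r>0$ such that*
$$\phi(x+rv)-\phi(x+rv')\ge r\big(x^*(v-v')-\eta\big)\qquad(v,v'\in RB_X).$$

*Proof.* Write $h=h_\phi$, and let $x^*$ be its derivative at $u$. Choose $\rho>0$ such that
$$h(u+\rho v)\le h(u)+\rho x^*(v)+\rho\eta/3\qquad(v\in RB_X).$$
By the definition of $h$, there are $x\in X$ and $t>0$ with
$$\phi(x+tu)-\phi(x-tu)\ge t\big(2h(u)-\rho\eta/3\big).$$
Put $r=t\rho$. For $v,v'\in RB_X$ we have
$$\phi(x+tu)-\phi(x+rv)\le t\,h(u-\rho v)\le th(u)-rx^*(v)+r\eta/3,$$
$$\phi(x+rv')-\phi(x-tu)\le t\,h(u+\rho v')\le th(u)+rx^*(v')+r\eta/3.$$
Subtract these two inequalities from the preceding one. ∎

For the rest of this section, $f:X\to Y$ is a Lipschitz quotient map. Multiplying $f$ by a scalar, we assume that $\operatorname{Lip}(f)\le1$ and that (1) holds. Write $D(y^*)=D(y^*\circ f)$. Then $D(y^*)\subset\|y^*\|B_{X^*}$.

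**Lemma 2.** *Let $(y_i^*)$ be a bounded net converging weak\* to $y^*$, with $\liminf_i\|y_i^*-y^*\|\ge t>0$. Let $x^*$ be an exposed slope of $y^*\circ f$, let $V$ be a weak\* neighbourhood of $x^*$, and let $0<\delta<bt$. Then for all sufficiently large $i$ there is*
$$w^*\in D(y_i^*)\cap V\quad\text{with}\quad\|w^*-x^*\|>\delta.$$

*Proof.* Let $M$ bound the norms of $y^*$ and all $y_i^*$. Choose a finite-dimensional subspace $E\subset X$ and $R\ge1$ such that
$$\|(w^*-x^*)|_E\|\le 2M/R\ \Longrightarrow\ w^*\in V.$$
Choose $\eta>0$ with $bt-3\eta>\delta$. Let $x,r$ be given by Lemma 1 for $\phi=y^*\circ f$, and put
$$g_i(v)=r^{-1}\langle y_i^*-y^*,\,f(x+rv)-f(x)\rangle .$$

The functions $g_i$ are equi-Lipschitz and tend to $0$ pointwise. So for large $i$ we have $|g_i|\le\eta$ on the compact set $RB_E$. By (1), $\sup_{B_X}g_i\ge b\|y_i^*-y^*\|$. So for large $i$ there is also $v_i\in B_X$ with $g_i(v_i)\ge bt-\eta$.

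Fix such an $i$. For every $e\in RB_E$,
$$\begin{aligned}
h_{D(y_i^*)}(v_i+e)&\ge r^{-1}\langle y_i^*,\,f(x+rv_i)-f(x-re)\rangle\\
&\ge x^*(v_i+e)-\eta+g_i(v_i)-g_i(-e)\\
&\ge x^*(v_i+e)+bt-3\eta .
\end{aligned}$$
That is,
$$\min_{e\in RB_E}\ \max_{w^*\in D(y_i^*)}(w^*-x^*)(v_i+e)\ge bt-3\eta>\delta.$$
Both sets are compact and convex, and the function is continuous and affine in each variable. The minimax theorem gives one $w^*\in D(y_i^*)$ such that
$$(w^*-x^*)(v_i)-R\,\|(w^*-x^*)|_E\|>\delta .$$
Hence $\|w^*-x^*\|>\delta$. Since $\|w^*-x^*\|\le2M$, we also get $\|(w^*-x^*)|_E\|\le2M/R$, so $w^*\in V$. ∎

For a weak\* compact convex set $K\subset X^*$ define
$$K^f=\{y^*\in B_{Y^*}:D(y^*)\subset K\}.$$
By (3), $K^f$ is weak\* compact and convex. The operation $K\mapsto K^f$ commutes with intersections, $\emptyset^f=\emptyset$, and $(B_{X^*})^f=B_{Y^*}$.

**Proposition 3.** *Let $X$ be Asplund and $0<\delta<b\varepsilon/2$. For every weak\* compact convex $K\subset X^*$ and every ordinal $\alpha$,*
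$$c_\varepsilon^\alpha(K^f)\subset\big(c_\delta^\alpha(K)\big)^f.$$
*In particular,*
$$Sz(Y,\varepsilon)\le Cz(Y,\varepsilon)\le Cz(X,b\varepsilon/3).\tag{5}$$

*Proof.* Let $y^*\in s_\varepsilon(K^f)$. Choose a net $(y_i^*)$ in $K^f$ converging weak\* to $y^*$, with $\|y_i^*-y^*\|>\varepsilon/2$. The sets $D(y^*)$ and $D(y_i^*)$ lie in $K$. By Lemma 2, every exposed slope of $y^*\circ f$ therefore belongs to $s_\delta(K)$. By (4), $D(y^*)\subset c_\delta(K)$.

Thus $s_\varepsilon(K^f)\subset(c_\delta(K))^f$. The right side is weak\* closed and convex, so it contains $c_\varepsilon(K^f)$. This is the case $\alpha=1$. The general case follows by transfinite induction, using monotonicity at successors and intersections at limits. Taking $K=B_{X^*}$ gives (5). ∎

## 4. The weighted game

Let $\mathcal F$ consist of the $1$-Lipschitz functions $X\to\mathbb R$ and the constant $-\infty$. For $h\in\mathcal F$ and $\tau>0$ put
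$$A^0_\tau h(u)=\inf_Z\ \sup_{z\in B_Z}h(u+\tau z),$$
where $Z$ runs over the closed finite-codimensional subspaces of $X$. This is the value of one round of weight $\tau$, in which one player chooses $Z$ and the other chooses $z$. Define recursively, with pointwise upper limits,
$$A^{\xi+1}_\tau h=\limsup_{n\to\infty}\,(A^\xi_{\tau/n})^n h,\qquad
A^\xi_\tau h=\limsup_{\zeta\uparrow\xi}A^\zeta_\tau h\quad(\xi\text{ a limit ordinal}).$$
This recursion mirrors the weighted trees $(\Gamma_\xi,\mathbb P_\xi)$ used in [C1].

Each $A=A^\xi_\tau$ maps $\mathcal F$ into itself and satisfies, for $a\in\mathbb R$,
$$h\le Ah\le h+\tau,\qquad A(h+a)=Ah+a,\qquad A\max\{h,h'\}=\max\{Ah,Ah'\}.\tag{6}$$
For $\xi=0$, the last identity holds because the subspaces $Z$ form a directed family. The general case follows by induction, since upper limits commute with finite maxima. In particular, $A$ is monotone.

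**Lemma 4.** *Let $K\subset B_{X^*}$ be weak\* compact, $\xi$ an ordinal, $\tau,\varepsilon>0$ and $0<\delta\le1$.*

(a) $A^\xi_\tau h_K\le\max\{h_K+\delta\tau,\ h_{s_\delta^{\omega^\xi}(K)}+\tau\}$.

(b) *If $K$ is convex, then* $A^\xi_\tau h_K\ge h_{c_\varepsilon^{\omega^\xi}(K)}+\varepsilon\tau/4$.

*Proof.* We use induction on $\xi$, for all $K$ and $\tau$ at once. The case $K=\emptyset$ is trivial.

*Part (a) for $\xi=0$.* Let $a<A^0_\tau h_K(u)$. For each $Z$ choose $z_Z\in B_Z$ and $x_Z^*\in K$ with $x^*_Z(u+\tau z_Z)>a$. Pass to a subnet along which $x_Z^*\to x^*$ weak\*. If $x^*\in s_\delta(K)$, we use the bound $a\le x^*(u)+\tau$. Otherwise, eventually $\|x_Z^*-x^*\|\le\delta$ and $Z\subset\ker x^*$, so $a\le x^*(u)+\delta\tau$.

*Part (b) for $\xi=0$.* Let $x^*\in s_\varepsilon(K)$. Take a net $x_i^*\to x^*$ in $K$ with $\|x_i^*-x^*\|>\varepsilon/2$. Fix $Z$, which we may assume lies in $\ker x^*$. Then
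$$\|x_i^*|_Z\|=\operatorname{dist}(x_i^*-x^*,Z^\perp).$$

We claim that the lower limit of this quantity is at least $\varepsilon/4$. If not, along a subnet there are $e_i^*\in Z^\perp$ with $\|x_i^*-x^*-e_i^*\|\le a<\varepsilon/4$. Since $Z^\perp$ is finite-dimensional, we may assume that $e_i^*\to e^*$ in norm. Weak\* lower semicontinuity gives $\|e^*\|\le a$. Then $\limsup\|x_i^*-x^*\|\le2a<\varepsilon/2$, a contradiction.

It follows that
$$\sup_{z\in B_Z}h_K(u+\tau z)\ge\liminf_i\big(x_i^*(u)+\tau\|x_i^*|_Z\|\big)\ge x^*(u)+\varepsilon\tau/4.$$
This proves (b), because $s_\varepsilon(K)$ and $c_\varepsilon(K)$ have the same support function.

*From $\xi$ to $\xi+1$.* Put $K_j=s_\delta^{\omega^\xi j}(K)$. Apply (a) $n$ times, using (6). For any fixed $m$ we get
$$\begin{aligned}
(A^\xi_{\tau/n})^nh_K&\le\max_{0\le j\le n}\Big\{h_{K_j}+\frac{(n-j)\delta\tau+j\tau}{n}\Big\}\\
&\le\max\Big\{h_K+\delta\tau+\frac{m\tau}{n},\ h_{K_m}+\tau\Big\}.
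\end{aligned}$$
Let $n\to\infty$, then let $m\to\infty$ and use (2). This gives (a). Applying (b) $n$ times gives
$$(A^\xi_{\tau/n})^nh_K\ge h_{c_\varepsilon^{\omega^\xi n}(K)}+\varepsilon\tau/4\ge h_{c_\varepsilon^{\omega^{\xi+1}}(K)}+\varepsilon\tau/4,$$
and (b) follows.

*Limit $\xi$.* Take upper limits in the inequalities for $\zeta<\xi$, using (2) and $\omega^\xi=\sup_{\zeta<\xi}\omega^\zeta$. ∎

**Proposition 5.** *Let $0<\varepsilon<1$.*

(a) *If $Sz(X)\le\omega^\xi$, then $Cz(X,\varepsilon)\le\omega^\xi$.*

(b) *Suppose that $Sz(X)\le\omega^{\xi+1}$. If $m,n\in\mathbb N$ satisfy $2^{-m}\le\varepsilon/8$ and $Cz(X,\varepsilon)>\omega^\xi n$, then*
$$n\le\frac{16}{\varepsilon}\sum_{l=1}^m2^{-l}\,Sz_\xi(X,2^{-l}).$$

For $\xi=0$, an estimate of the type in (b) appears in [GKL2].

*Proof.* Write $B=B_{X^*}$ and $A=A_1^\xi$.

(a) Lemma 4(a) with $\delta=\varepsilon/5$ gives $Ah_B(0)\le\varepsilon/5$. If $c_\varepsilon^{\omega^\xi}(B)$ were nonempty, Lemma 4(b) would give $Ah_B(0)\ge\varepsilon/4$.

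(b) Write $d_l=s_{2^{-l}}^{\omega^\xi}$. We first show that every weak\* compact $K\subset B$ satisfies
$$Ah_K\le\max\Big\{h_K+2^{-m},\ \max_{1\le l\le m}\big(h_{d_l(K)}+2^{1-l}\big)\Big\}.\tag{7}$$

Fix $u\in X$ and $\eta>0$. Given $x^*\in K$, let $l\in\{1,\dots,m\}$ be least with $x^*\in d_l(K)$, and put $l=m+1$ if there is none. Then $x^*(u)+2^{1-l}$ is at most the right side of (7) at $u$.

Choose a weak\* closed neighbourhood $V$ of $x^*$ on which evaluation at $u$ is at most $x^*(u)+\eta$. If $l\ge2$, require also that $V\cap d_{l-1}(K)=\emptyset$, so that $d_{l-1}(K\cap V)=\emptyset$. By Lemma 4(a) if $l\ge2$, and by (6) if $l=1$,
$$Ah_{K\cap V}(u)\le x^*(u)+\eta+2^{1-l}.$$
Finitely many of the sets $V$ cover $K$, and $A$ preserves finite maxima. Letting $\eta\to0$ proves (7).

For an $m$-tuple $\mathbf j=(j_1,\dots,j_m)$ of nonnegative integers, put $K_{\mathbf j}=\bigcap_l d_l^{\,j_l}(B)$. Then $d_l(K_{\mathbf j})\subset K_{\mathbf j+\mathbf e_l}$, where $\mathbf e_l$ is the $l$-th unit vector. Iterating (7) gives
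$$A^nh_B\le n2^{-m}+\max_{j_1+\dots+j_m\le n}\Big(h_{K_{\mathbf j}}+\sum_{l=1}^m2^{1-l}j_l\Big).$$
If $K_{\mathbf j}\ne\emptyset$, then $j_l<Sz_\xi(X,2^{-l})$ for every $l$. On the other hand, $c_\varepsilon^{\omega^\xi n}(B)\neq\emptyset$, so Lemma 4(b) gives $A^nh_B(0)\ge n\varepsilon/4$. Therefore
$$\frac{n\varepsilon}4\le\frac{n\varepsilon}8+2\sum_{l=1}^m2^{-l}Sz_\xi(X,2^{-l}),$$
which is the assertion. ∎

## 5. Proofs of Theorem A, Corollary B and Theorem C

**Proof of Theorem A.** If $X$ is not Asplund there is nothing to prove. Otherwise $Sz(X)=\omega^\zeta$ for some $\zeta$. Then (5) and Proposition 5(a) give $Sz(Y)\le\omega^\zeta$.

Now fix $\xi$. We may assume that $\mathbf p_\xi(X)<\infty$. If $Sz(X)\le\omega^\xi$, both power types are $0$. Otherwise $\mathbf p_\xi(X)\ge1$ by (F2).

Let $q>\mathbf p_\xi(X)$, so that $q>1$ and $Sz_\xi(X,2^{-l})=O(2^{lq})$. Take the least admissible $m$ in Proposition 5(b). The bound there is then
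$$O\big(\varepsilon^{-1}2^{m(q-1)}\big)=O(\varepsilon^{-q}).$$
By (5), $Sz_\xi(Y,\varepsilon)=O(\varepsilon^{-q})$, so $\mathbf p_\xi(Y)\le q$.

For a bi-Lipschitz bijection, apply these inequalities to the map and its inverse. ∎

**Proof of Corollary B.** We use the classical linear classification; see [Ro].

* If $K$ is uncountable, then $C(K)$ is isomorphic to $C[0,1]$ (Milutin), and its Szlenk index is $\infty$.
* If $K$ is countably infinite, then $C(K)$ is isomorphic to $C([0,\omega^{\omega^\alpha}])$ for some countable $\alpha$ (Bessaga–Pełczyński), and its Szlenk index is $\omega^{\alpha+1}$ (Samuel).

So the Szlenk index determines the isomorphism class, and Theorem A gives the first assertion.

If $C(L)$ is a Lipschitz quotient of $C(K)$, then $Sz(C(L))\le Sz(C(K))$. Hence the model compactum for $L$ in this list embeds homeomorphically into the one for $K$. Restriction of functions is then a linear quotient map between the model spaces. The converse implications are trivial. ∎

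**Proof of Theorem C.** For $t>0$ let
$$\theta_X(t)=\inf\big\{\liminf_i\|x^*+x_i^*\|-1\big\},$$
where the infimum is over unit vectors $x^*$ and bounded weak\* null nets with $\liminf_i\|x_i^*\|\ge t$.

By the standard duality (see [GKL2, BL]), $X$ is AUS exactly when $\theta_X(t)>0$ for all $t>0$. It is AUS of power type $p$ exactly when $\theta_X(t)\ge at^{p/(p-1)}$ on $(0,1]$ for some $a>0$. Subspaces of $c_0$ satisfy $\theta_X(t)\ge t$. Conversely, a separable space with $\theta_X(t)\ge at$ for some $a>0$ and all $t>0$ embeds isomorphically in $c_0$ [GKL1].

All three properties imply that $X$ is Asplund, and continuous surjections preserve separability. It therefore suffices to prove the following claim.

*Claim. If $X$ is Asplund and $f$ is normalized as in Section 3, then $Y$ has an equivalent norm $|\cdot|$ with $\theta_{(Y,|\cdot|)}(t)\ge\theta_X(bt)$ for all $t>0$.*

Put
$$|y^*|=\operatorname{Lip}(y^*\circ f)=\sup\{\|x^*\|:x^*\in D(y^*)\}.$$
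This norm is weak\* lower semicontinuous, and $b\|y^*\|\le|y^*|\le\|y^*\|$ by (1). So it is dual to an equivalent norm on $Y$.

Let $|y^*|=1$, and let $(y_i^*)$ be a bounded weak\* null net with $\liminf|y_i^*|\ge t$. Then also $\liminf\|y_i^*\|\ge t$. Fix $a>\liminf|y^*+y_i^*|$ and $0<\eta<1$. By (4), $y^*\circ f$ has an exposed slope $x^*$ with $1-\eta<\|x^*\|\le1$.

Let $V$ be a weak\* neighbourhood of $x^*$ and let $0<\delta<bt$. Apply Lemma 2 at a large index $i$ with $|y^*+y_i^*|<a$. It gives $w^*_{V,\delta}\in V$ such that
$$\|w^*_{V,\delta}\|\le a,\qquad\|w^*_{V,\delta}-x^*\|>\delta.$$
As $V$ shrinks and $\delta\uparrow bt$, the differences $w^*_{V,\delta}-x^*$ form a net admissible for $\theta_X(bt)$. Hence
$$1+\theta_X(bt)\le\liminf\Big\|\frac{x^*}{\|x^*\|}+w^*_{V,\delta}-x^*\Big\|\le a+\eta.$$
This proves the claim. ∎

## 6. Proof of Theorem D

Let $2<p<\infty$ and $q=p/(p-1)$. We use two published theorems.

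* [BJLPS] A uniform quotient of $L_p[0,1]$ is isomorphic to a linear quotient of $L_p[0,1]$.
* Johnson [J]. Let $W$ be a closed subspace of $L_q[0,1]$, $1<q<2$. Suppose there is $C$ such that every normalized weakly null sequence in $W$ has a subsequence $C$-equivalent to the unit vector basis of $\ell_q$. Then $W$ embeds isomorphically in $\ell_q$.

Let $f:\ell_p\to Y$ be a uniform quotient map. Since $\ell_p$ is a linear quotient of $L_p$, the first theorem shows that $Y$ is reflexive and $Y^*$ embeds in $L_q$.

A uniformly continuous map on a Banach space is Lipschitz for large distances. After scaling, we may assume that $\|f(x')-f(x)\|\le\|x'-x\|$ whenever $\|x'-x\|\ge1$. Choose $b\in(0,1]$ with $f(B(x,1))\supset B(f(x),b)$ for all $x$. Iterating this inclusion gives
$$\sup_{x'\in B(x,r)}\langle y^*,f(x')-f(x)\rangle\ge b(r-1)\|y^*\|\qquad(r\ge0).\tag{8}$$

For integers $k\ge0$ put
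$$N_k(y^*)=\sup\Big\{\frac{\langle y^*,f(x')-f(x)\rangle}{\|x'-x\|}:\ \|x'-x\|\ge2^k\Big\}.$$
These are weak\* lower semicontinuous seminorms, and $N_{k+1}\le N_k\le\|\cdot\|$. For all $x,x'$,
$$\langle y^*,f(x')-f(x)\rangle\le N_k(y^*)\big(\|x'-x\|+2^{k+1}\big).\tag{9}$$
To see this, pass through a point at distance $2^k$ from $x'$ and at distance $\|x'-x\|+2^k$ from $x$.

The next lemma is the large-scale counterpart of Lemmas 1 and 2.

**Lemma 6.** *For every $\gamma>0$ there are $\sigma>0$ and an integer $j\ge2$ with the following property. Suppose that $\|y^*\|\le1$, $k\ge j$ and $N_{k-2}(y^*)-N_k(y^*)\le\sigma$. Then every weak\* null sequence $(y_n^*)$ with $\|y_n^*\|=t\le1$ satisfies*
$$\liminf_n N_{k-j}(y^*+y_n^*)^q\ge N_k(y^*)^q+(bt)^q-\gamma.$$

*Proof.* Put $\eta=\gamma/36$. Since $\ell_p$ is uniformly smooth, there is $\rho\in(0,1/4]$ such that every unit vector $e$, with norming functional $e^*$, satisfies
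$$\|e+\rho v\|\le1+\rho e^*(v)+\rho\eta\qquad(\|v\|\le2).$$
Put $\sigma=\rho\eta$, and choose $j\ge2$ with $2^{2-j}\le\rho\eta$.

Write $\phi=y^*\circ f$ and $\nu=N_k(y^*)\le1$. Choose $x$, a unit vector $e$ and $d\ge2^{k-1}$ with
$$\phi(x+de)-\phi(x-de)\ge d(2\nu-\sigma).$$
Put $r=d\rho$. Then $1/r\le2^{k-j+1}/r\le\eta$.

For $\|v\|\le2$ we have $1/2\le\|e\pm\rho v\|\le3/2$, so $d\|e\pm\rho v\|\ge2^{k-2}$. Since $N_{k-2}(y^*)\le\nu+\sigma$, the subtraction used in Lemma 1 gives, for $\|v\|,\|v'\|\le2$,
$$\begin{aligned}
\phi(x+rv)-\phi(x+rv')&\ge d(2\nu-\sigma)-d(\nu+\sigma)\big(\|e-\rho v\|+\|e+\rho v'\|\big)\\
&\ge r\big(\nu e^*(v-v')-6\eta\big).
\end{aligned}\tag{10}$$

Pass to a subsequence along which $N_{k-j}(y^*+y_n^*)$ tends to its lower limit $\Lambda\le2$. Put $S=(\nu^q+(bt)^q)^{1/q}\le2$. Choose $\alpha,\beta\ge0$ with
$$\alpha^p+\beta^p=1,\qquad\alpha\nu+\beta bt=S.$$

The functions $g_n(v)=r^{-1}\langle y_n^*,f(x+rv)-f(x)\rangle$ tend to $0$ pointwise. By (8), there are $v_n$ with $\|v_n\|\le\beta$ and $\liminf g_n(v_n)\ge\beta bt-\eta$. Passing to a further subsequence, assume that $v_n\to v$ weakly.

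In $\ell_p$, every vector $z$ and weakly null sequence $(z_n)$ satisfy $\|z+z_n\|^p-\|z\|^p-\|z_n\|^p\to0$. Using this twice gives
$$\limsup\|v_n-v\|\le\beta,\qquad\limsup\|\alpha e+v_n-v\|\le1.$$

Apply (9) and (10) to the points $x+rv_n$ and $x+r(v-\alpha e)$. We obtain
$$N_{k-j}(y^*+y_n^*)\big(\|\alpha e+v_n-v\|+\eta\big)\ge\nu e^*(\alpha e+v_n-v)-6\eta+g_n(v_n)-g_n(v-\alpha e).$$
In the limit, $\Lambda(1+\eta)\ge S-7\eta$, so $\Lambda\ge S-9\eta$. The function $s\mapsto s^q$ is increasing and $4$-Lipschitz on $[0,2]$. Hence $\Lambda^q\ge S^q-36\eta$, as required. ∎

**Lemma 7.** *For every normalized weak\* null sequence $(y_n^*)$ and every $l\in\mathbb N$, there are $n_1<\dots<n_l$ such that*
$$\Big\|\sum_{i=1}^l\epsilon_iy^*_{n_i}\Big\|\ge b\,(l/2)^{1/q}\qquad\text{for all signs }\epsilon_i.$$

*Proof.* Put $t=1/l$ and $\gamma=(bt)^q/5$. Take $\sigma,j$ from Lemma 6, and choose $m$ with $(j+2/\sigma)/m\le\gamma$. Define
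$$\Phi(y^*)=\frac1m\sum_{k=0}^{m-1}N_k(y^*)^q\le\|y^*\|^q.$$

Let $\|y^*\|\le1$. Since $\sum_{k\ge2}(N_{k-2}(y^*)-N_k(y^*))\le2$, Lemma 6 applies to all but at most $2/\sigma$ of the integers $k\ge j$. For the exceptional $k$, lower semicontinuity still gives
$$\liminf_nN_{k-j}(y^*\pm ty_n^*)\ge N_{k-j}(y^*)\ge N_k(y^*).$$
Average the $q$-th powers over $k=j,\dots,j+m-1$. The shift of indices costs at most $j/m$, so
$$\liminf_n\Phi(y^*\pm ty_n^*)\ge\Phi(y^*)+(bt)^q-\gamma-\frac{j+2/\sigma}{m}>\Phi(y^*)+\frac{(bt)^q}2.$$

Choose $n_1<\dots<n_l$ successively. At step $s$, apply this inequality to the finitely many vectors $t\sum_{i<s}\epsilon_iy_{n_i}^*$, all of which lie in $B_{Y^*}$. For every choice of signs we obtain
$$t^q\Big\|\sum_{i=1}^l\epsilon_iy_{n_i}^*\Big\|^q\ge\Phi\Big(t\sum_{i=1}^l\epsilon_iy_{n_i}^*\Big)\ge \frac{l(bt)^q}2.\qquad∎$$

**End of the proof.** Let $W\subset L_q[0,1]$ be isomorphic to $Y^*$. Write $\mathbb E$ for the average over signs. By Lemma 7 and the contraction principle, there is $\kappa>0$ with the following property. For every normalized weakly null $(w_n)$ in $W$ and every $l$, there are $n_1<\dots<n_l$ with
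$$\Big(\mathbb E\Big\|\sum_{i=1}^l\epsilon_iw_{n_i}\Big\|_q^q\Big)^{1/q}\ge\kappa\, l^{1/q}.\tag{11}$$
Since $1<q<2$, every finite family $(u_i)$ in $L_q$ satisfies
$$\int\max_i|u_i|^q\le\mathbb E\Big\|\sum_i\epsilon_iu_i\Big\|_q^q\le\int\Big(\sum_i|u_i|^2\Big)^{q/2}\le\sum_i\|u_i\|_q^q.\tag{12}$$

Fix a normalized weakly null sequence $(w_n)$ in $W$. We use the subsequence splitting lemma and the unconditionality of the Haar basis (see [AK]). After passing to a subsequence, we may assume that:

* $(w_n)$ is $C_q$-unconditional, where $C_q$ depends only on $q$;
* there are disjoint sets $\Omega_n$ such that the functions $|w_n|^q1_{\Omega_n^c}$ are uniformly integrable;
* $\|w_n1_{\Omega_n}\|_q$ converges to some $\lambda$.

Let $\eta>0$. By uniform integrability there is $M$ such that, for large $n$, we can write $w_n=u_n+u_n'$ with $|u_n|\le M$ and $\|u_n'\|_q\le\lambda+\eta$. Apply (11) to a tail of the sequence, and (12) to the two parts. This gives
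$$\kappa\, l^{1/q}\le Ml^{1/2}+(\lambda+\eta)l^{1/q}\qquad\text{for every }l.$$
Since $q<2$ and $\eta$ is arbitrary, $\lambda\ge\kappa$.

Discard finitely many terms so that $\|w_n1_{\Omega_n}\|_q\ge\kappa/2$ for all $n$. The sets $\Omega_n$ are disjoint, so (12) gives, for finitely supported scalars $(a_n)$,
$$(\kappa/2)^q\sum|a_n|^q\le\mathbb E\Big\|\sum\epsilon_na_nw_n\Big\|_q^q\le\sum|a_n|^q.$$
By unconditionality, $(w_n)$ is equivalent to the unit vector basis of $\ell_q$, with a constant depending only on $q$ and $\kappa$. Johnson's theorem shows that $Y^*$ embeds in $\ell_q$. Since $Y$ is reflexive, it is isomorphic to a quotient of $\ell_p$. ∎

## 7. Scope of Theorem A

Theorem A fails for uniform homeomorphisms. Ribe [Ri] constructed a separable reflexive space that is uniformly homeomorphic to a space containing $\ell_1$. Also, according to the recent preprint [O], Lipschitz isomorphic separable spaces need not be linearly isomorphic. So even the separable case of the invariance statement cannot be reduced to linear invariance.
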